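\documentclass[oneside,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcounter{thm}[section]
\renewcommand{\thethm}{\thesection.\arabic{thm}}
\newenvironment{thm}[1]{\par\medskip\refstepcounter{thm}\noindent\textbf{\thethm. #1.}\ \itshape}{\par\medskip}
\newcommand{\parbf}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\parit}[1]{\par\medskip\noindent\textit{#1}}
\newcommand{\qeds}{\hfill$\square$\par\medskip}
\newcommand{\CAT}{\mathrm{CAT}(0)}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\Types}{\mathcal{T}}
\DeclareMathOperator{\Link}{Link}

\begin{document}

\title{Ramified covers without flats and\\ fibrations over the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every compact virtually special cube complex has a finite ramified cover which is non-positively curved and has Gromov hyperbolic fundamental group.

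We apply this to complexes of two kinds: flat tori and Salvetti complexes.

Tori give, in every odd dimension $n\ge 5$, a closed non-positively curved Riemannian manifold that has hyperbolic fundamental group and fibers over the circle. Salvetti complexes give subgroups of hyperbolic groups with the finiteness properties of Bestvina--Brady groups; in particular, a subgroup of type $\FP$ that is not finitely presented.
\end{abstract}

\section{Introduction}

This article is about \emph{ramified covers} of non-positively curved cube complexes. Ramifying along a convex subset of codimension $2$ keeps the curvature non-positive and destroys the flat planes that cross this subset. Usually it creates new flat planes as well. We want to get rid of all of them, so that the fundamental group becomes hyperbolic in the sense of Gromov.

Two examples matter most: the flat torus $\TT^n$, and the Salvetti complex of a right-angled Artin group.

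\parbf{Tori and the fibering question.}
Many closed hyperbolic $3$-manifolds fiber over the circle. The following question asks whether this phenomenon persists in higher dimensions, at least coarsely.

\begin{thm}{Fibering question}\label{question}
Is there a closed aspherical manifold of dimension $n\ge5$ that has hyperbolic fundamental group and fibers over the circle?
\end{thm}

Gromov \cite[\S4.4]{gromov} proposed to obtain such a manifold as a ramified cover of $\TT^5$. Bestvina found that the proposed groups contain $\ZZ^2$; see the account in \cite{brady}. One expects a negative answer for even $n$, since a manifold fibered over the circle has zero Euler characteristic.

Italiano, Martelli and Migliorini \cite{IMM} constructed a cusped hyperbolic $5$-manifold that fibers. By filling its cusps they obtained a fibered pseudomanifold with hyperbolic fundamental group. Fujiwara \cite{fujiwara} filled the cusps so as to get a closed fibered $5$-manifold of non-positive curvature, whose group is only relatively hyperbolic. Hyperbolic groups of arbitrarily large dimension that map onto $\ZZ$ with finitely generated kernel are given in \cite{LMSSW}. In the opposite direction, Avramidi, Okun and Schreve \cite{AOS} found odd-dimensional closed aspherical manifolds with hyperbolic groups that do not fiber even virtually. To our knowledge, Question~\ref{question} has remained open in every odd dimension.

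\begin{thm}{Theorem}\label{thm:torus}
For every $n\ge2$ there is a finite ramified cover $M\to\TT^n$ with the following properties.
\begin{itemize}
\item[(a)] $M$ is a closed smooth manifold that admits a Riemannian metric of non-positive sectional curvature.
\item[(b)] $\pi_1M$ is hyperbolic.
\item[(c)] If $n$ is odd, then $M$ fibers smoothly over the circle.
\end{itemize}
\end{thm}

\begin{thm}{Corollary}\label{cor:fiber}
In every even dimension $\ge4$ there is a closed aspherical manifold whose fundamental group is not hyperbolic, but embeds in a hyperbolic group. In particular, this group contains neither $\ZZ^2$ nor any other Baumslag--Solitar group.
\end{thm}

The first non-hyperbolic subgroup of a hyperbolic group with a finite classifying space was found in \cite{IMM}; there the classifying space is a four-dimensional pseudomanifold.

\parbf{Salvetti complexes and finiteness properties.}
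Brady \cite{brady} used a ramified cover of a product of three graphs to find a finitely presented subgroup of a hyperbolic group that is not of type $\FP_3$. Subgroups of type $\mathrm F_m$ but not $\mathrm F_{m+1}$ were obtained by Llosa Isenrich, Martelli and Py \cite{LIMP} for $m=3$, and by Llosa Isenrich and Py \cite{LIP} for all $m$; the latter lie in complex hyperbolic lattices. Subgroups of type $\FP_2$ that are not finitely presented were constructed in \cite{kropholler}.

We show that the theorem of Bestvina and Brady \cite{BB} on right-angled Artin groups has a full analogue for hyperbolic groups.

\begin{thm}{Theorem}\label{thm:BB}
For every non-empty finite simplicial complex $K$ there is a torsion-free hyperbolic group $G$ and an epimorphism $G\to\ZZ$ whose kernel $H$ has the following properties.
\begin{itemize}
\item[(a)] For a non-zero commutative ring $A$ and $m\ge1$, the group $H$ is of type $\FP_m(A)$ if and only if $\tilde H_p(K;A)=0$ for all $p<m$.
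\item[(b)] $H$ is finitely presented if and only if $K$ is connected and simply connected.
\item[(c)] If $K$ is acyclic, then $H$ is of type $\FP$.
\end{itemize}
\end{thm}

Taking $K$ acyclic but not simply connected, we get a subgroup of a hyperbolic group that is of type $\FP$ and is not finitely presented.

Both theorems follow from the next one, which is the main technical result. Virtually special complexes are recalled in Section~\ref{sec:prelim}. A \emph{simple ramification} is a finite cover with ramification of order two along some intersections of pairs of hyperplanes; it is defined in Section~\ref{sec:simple}.

\begin{thm}{Theorem}\label{thm:main}
Every compact connected virtually special cube complex can be transformed by finitely many simple ramifications into a virtually special cube complex with hyperbolic fundamental group.
\end{thm}

\parbf{About the proof of Theorem \ref{thm:main}.}
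Our approach resembles the principle used by Panov and Petrunin in \cite[Theorems 6.2 and 8.1]{PP}: a ramification has the desired curvature properties once the singular locus leaves no large piece of the model space untouched. For them this piece is a spherical ball, and the conclusion is the $\mathrm{CAT}(1)$ condition. For us it is a flat square, and the conclusion is hyperbolicity. Non-positive curvature of ramified covers goes back to Gromov \cite{gromov}; see also \cite{CD}.

So the locus has to be dense enough to pierce every large flat square. It also has to be sparse, since two nearby parallel components create a new flat. We reconcile these demands by using covers that are far from regular. The possible loci are divided into finitely many sparse classes, and we ramify along one class at a time. Each time we use only a few lifts of every locus, chosen at random.

The choice is so sparse that the preimage of a ball of a prescribed radius has bounded components; this prevents flats of new types. On the other hand, an $R\times R$ square escapes the chosen lifts with probability at most $e^{-\delta\cdot R^2}$, while there are at most $e^{C\cdot R}$ squares to consider. In this way one type of flats is removed, and the number of types is finite.

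\section{Remarks and open questions}

\parbf{Why irregular covers.}
Suppose that a flat annulus has both boundary circles in the branch locus and its interior misses the locus. If the cover is ramified at all preimages of the locus, then every lift of the annulus can be continued by another lift across each of its boundary circles. Eventually the lifts close up into a torus. In our covers the preimage of a narrow annulus is made of annuli arranged along finite trees, and it does not close up.

\parbf{Negative curvature.}
The metric in Theorem~\ref{thm:torus} is flat on an open set, although its universal cover contains no flat plane. Our argument does not answer the following question, and it says nothing about manifolds of constant curvature.

\begin{thm}{Question}
Can the manifolds in Theorem~\ref{thm:torus} be chosen to admit metrics of negative sectional curvature?
\end{thm}

\parbf{Size of the covers.}
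The proof passes to deep finite covers many times, so the resulting degrees are enormous. It would be interesting to have an explicit cover of $\TT^5$ with hyperbolic fundamental group.

\section{Preliminaries}\label{sec:prelim}

\parbf{Cube complexes.}
We refer to \cite{BH,HW} for the background. Throughout, $X$ is a compact connected cube complex whose links are flag simplicial complexes, and $Y$ is its universal cover; so $Y$ is $\CAT$. Distances are measured in the $\CAT$ metric, unless they are called combinatorial. We use the following standard facts.
\begin{itemize}
\item An edge path in $Y$ is a combinatorial geodesic if and only if it crosses no hyperplane twice.
\item Two edges at a vertex span a square if and only if their hyperplanes cross.
\item A connected subcomplex is convex if its links are full subcomplexes of the links of $Y$. Every finite subcomplex lies in a finite convex one.
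\item The \emph{open carrier} of a hyperplane $U$, that is, the union of the open cubes that meet $U$, is the product $(0,1)\times U$. If $U$ crosses $V$, then $U\cap V$ is convex and the two open carriers intersect in $(0,1)^2\times(U\cap V)$.
\end{itemize}

\parbf{Grids.}
An \emph{$R$-grid} is a cubical map $[0,R]^2\to Y$ that preserves combinatorial distances; here $R$ is an integer. A \emph{quadrant} is such a map defined on $[0,\infty)^2$. The restrictions to the two coordinate axes are the \emph{horizontal} and \emph{vertical sides}.

Filling in squares one at a time, we see that two geodesic edge paths of length $R$ with a common origin are the sides of a grid if and only if every hyperplane crossed by the first crosses every hyperplane crossed by the second. The grid is determined by its sides.

For the next statement see \cite{CDEHV} or \cite[Theorem 3.1]{genevois}.

\begin{thm}{Grid criterion}\label{grid}
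The group $\pi_1X$ is hyperbolic if and only if, for some $R$, there is no $R$-grid in $Y$.
\end{thm}

\parbf{Labellings.}
A function on the set of hyperplanes of $Y$ is \emph{periodic} if it is invariant under a finite-index subgroup of $\pi_1X$. Such a function takes finitely many values. We regard it also as a function on edges.

\begin{thm}{Definition}\label{def:label}
A labelling of $Y$ is a periodic function on its hyperplanes such that
\begin{itemize}
\item[(i)] distinct edges at a vertex have distinct labels;
\item[(ii)] whether two edges at a vertex span a square depends only on their labels.
\end{itemize}
The complex $X$ is virtually special if $Y$ admits a labelling.
\end{thm}

This is the notion of Haglund and Wise \cite{HW}, in the form adapted to right-angled Coxeter groups. Two labels are \emph{adjacent} if they occur on crossing hyperplanes. Note that any periodic function that refines a labelling is a labelling.

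\begin{thm}{Separation lemma}\label{lem:sep}
For a labelling $\ell$ of $Y$ there is a constant $C$ with the following property. For any $R\ge1$ there is a labelling $\ell_R$ that refines $\ell$, is invariant under a subgroup of index at most $e^{C\cdot R}$ in $\pi_1X$, and takes different values on any two distinct hyperplanes at distance at most $R$.
\end{thm}

\parit{Proof.}
Let $S$ be the set of labels, and let $W$ be the right-angled Coxeter group on $S$ in which adjacent labels commute. Reading the labels along edge paths from a base vertex defines a cubical map from $Y$ to the Davis complex of $W$. It is equivariant with respect to a homomorphism $h\colon\Gamma\to W$, where $\Gamma<\pi_1X$ is the stabilizer of $\ell$. By (i) and (ii) this map is a local isometry, and hence an embedding with convex image. Therefore each hyperplane $U$ of $Y$ determines a reflection $r_U\in W$, and distinct hyperplanes determine distinct reflections.

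The Tits representation embeds $W$ in $\mathrm{GL}_{|S|}(\ZZ)$. Suppose $U\ne V$ are at distance at most $R$. After a simultaneous conjugation, $r_U$ and $r_V$ are words of length $O(R)$, so their matrix entries are at most $e^{O(R)}$ in absolute value. Thus there is an integer $q=e^{O(R)}$ such that $r_U\not\equiv r_V\pmod q$ for all such pairs. Set
\[\ell_R(U)=(\ell(U),\ r_U\bmod q).\]
This function is invariant under the kernel of $h\bmod q$, whose index in $\Gamma$ is at most $q^{|S|^2}$.
\qeds

\parbf{Colors and types.}
A \emph{coloring} of $Y$ is a periodic function that takes different values on crossing hyperplanes. For example, any labelling is a coloring. We fix a coloring and consider only labellings that refine it. Labels will change many times, but the set of colors will stay the same.

Let $I$ and $J$ be disjoint sets of colors. A grid or quadrant \emph{has type $(I,J)$} if the colors on its horizontal side belong to $I$ and the colors on its vertical side belong to $J$. Every grid has at least one type. Denote by $\Types(Y)$ the finite set of all types of quadrants in $Y$.

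Since $Y$ is locally finite and cocompact, $(I,J)\in\Types(Y)$ if and only if $Y$ contains arbitrarily large grids of type $(I,J)$. By the grid criterion, $\pi_1X$ is hyperbolic if $\Types(Y)=\emptyset$.

\parbf{Salvetti complexes.}
Let $L$ be a finite flag complex. Its Salvetti complex has one vertex, an oriented loop for each vertex of $L$, and a $d$-torus for each simplex with $d$ vertices. If $L$ is a simplex, we get $\TT^n=\RR^n/\ZZ^n$.

Color an edge of the universal cover by the corresponding generator $v$ of the fundamental group. Label it by $v$ together with the parity of the exponent sum of $v$ at its initial vertex. This is a labelling, so Salvetti complexes are virtually special.

\section{Simple ramifications}\label{sec:simple}

Fix a labelling of $Y$ with label set $S$, invariant under a finite-index subgroup $\Gamma$. Fix two colors $i\ne j$ and a set $P$ of pairs of labels $(s,t)$, where $s$ has color $i$ and $t$ has color $j$. If two crossing hyperplanes $U$ and $V$ are labelled by a pair in $P$, we call $U\cap V$ a \emph{chosen locus}. The hyperplanes of a cube have distinct colors, so each cube meets at most one chosen locus.

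We will ramify along the chosen loci by means of dihedral groups. Similar finite quotients of Coxeter groups were used by Januszkiewicz and \'Swi\c{a}tkowski \cite{JS}.

For $p\in P$ let $D_p=\langle a_p,b_p\mid a_p^2,\ b_p^2,\ (a_pb_p)^4\rangle$, and set
\[Q=\ZZ_2^S\times\prod_{p\in P}D_p.\]
For $s\in S$ define an involution $q_s\in Q$ as follows. Its component in $\ZZ_2^S$ is the basis vector of $s$. Its component in $D_p$ is $a_p$ if $s$ is the first entry of $p$, is $b_p$ if $s$ is the second entry, and is trivial otherwise. Then $q_sq_t$ has order $4$ if $(s,t)\in P$, and all other pairs of these involutions commute.

Consider the graph with vertices $(x,q)$, where $x$ is a vertex of $Y$ and $q\in Q$. Join $(x,q)$ to $(x',qq_s)$ whenever $xx'$ is an edge labelled $s$. This graph covers the $1$-skeleton of $Y$. Over a cube that misses the chosen loci the cover is trivial. Over a cube that meets one, each component is the $1$-skeleton of the product of an octagon and a cube, and the octagon wraps twice around the square dual to the locus.

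Fill in all these cubes and products; we call them \emph{cells}. We get a complex $\hat Y$ and a finite cover $\hat Y\to Y$ that is ramified with order two along the chosen loci. The link of a cell is isomorphic to the link of the cube below it.

Subdivide each $d$-cube of $Y$ into $2^d$ equal cubes, and lift this subdivision and its metric to $\hat Y$. The new vertices are the centers of the cells. The new cubes correspond to pairs of cells $\sigma\subset\tau$. The cube $[\sigma,\tau]$ has dimension $\dim\tau-\dim\sigma$, and
\begin{equation}\label{eq:link}
\Link[\sigma,\tau]=\Sigma_\sigma*\Link\tau,
\end{equation}
where $\Sigma_\sigma$ is the link of the center of $\sigma$ in $\sigma$. The complex $\Sigma_\sigma$ is a join of $0$-spheres and at most one $8$-cycle. Therefore all links are flag.

The group $\Gamma$ acts on $\hat Y$ by $g(x,q)=(gx,q)$. A component $X'$ of the cube complex $\hat Y/\Gamma$ will be called a \emph{simple ramification} of $X$. We use the same term for the map $Y'\to Y$ of universal covers.

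This map preserves the lengths of paths. Each hyperplane of $Y'$ is mapped into a parallel copy of a hyperplane of $Y$; we say that it \emph{lies over} that hyperplane, and give it the same color.

\begin{thm}{Observation}\label{obs}
Let $U\cap V$ be a chosen locus. A loop in $(0,1)^2\times(U\cap V)$ that winds once around $U\cap V$ has no closed lift to $Y'$.
\end{thm}

Indeed, each component of the preimage of this set is the product of an open octagon and $U\cap V$.

\begin{thm}{Proposition}\label{prop:special}
A simple ramification is virtually special.
\end{thm}

\parit{Proof.}
It is sufficient to find a $\Gamma$-invariant function on the edges of the subdivided complex $\hat Y$ that agrees on opposite sides of squares and satisfies (i) and (ii) of Definition~\ref{def:label}.

Let $Q_s<Q$ be generated by all $q_t$ with $t\ne s$. An edge joins the center of a cell $\tau$ to the center of its facet $\sigma$. Exactly one old label $s$ occurs in $\tau$ but not in $\sigma$. Give the edge the new label
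\[(s,\ qQ_s),\]
where $(x,q)$ is a vertex of $\sigma$. The coset does not depend on the choice of the vertex. The cells of a square $[\sigma,\tau]$ have a common vertex, so its opposite sides get equal labels.

Consider the edges at the center of a cell $\tau$. They lead either \emph{up}, to a cell that has $\tau$ as a facet, or \emph{down}, to a facet of $\tau$.

The edges leading up have distinct old labels, and these do not occur in $\tau$. An old label $s$ that occurs in $\tau$ is carried by two or four edges leading down. If there are two, their cosets differ in the $s$-coordinate of $\ZZ_2^S$. If there are four, they correspond to alternate sides of an octagon labelled by some $p\in P$. Then their cosets project to the four distinct cosets of $\langle a_p\rangle$ or $\langle b_p\rangle$ in $D_p$. This proves (i).

To prove (ii), we show that two edges at the center of $\tau$, labelled $(s,qQ_s)$ and $(t,q'Q_t)$, span a square if and only if
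\begin{itemize}
\item $s$ and $t$ are adjacent, and
\item if $s$ and $t$ form a pair $p\in P$, then the images of the two cosets in $D_p$ intersect.
\end{itemize}
Suppose one of the edges leads up. Then the two cosets are represented by a common vertex, so the second condition holds. The edges span a square exactly when $s$ and $t$ are adjacent; this follows from (ii) for $Y$, since the links of $Y$ are flag.

Suppose both edges lead down. They span a square exactly when the two facets meet. If $s=t$, the facets are disjoint and the first condition fails. If $s\ne t$, the labels are adjacent, and the facets meet unless they come from non-consecutive sides of an octagon. The latter happens exactly when the second condition fails.
\qeds

\section{Removing one type of flats}

\begin{thm}{Proposition}\label{prop:step}
Let $X$ be virtually special, and let $(I,J)\in\Types(Y)$ be minimal with respect to inclusion. Then there is a sequence of simple ramifications
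\[Y_k\to\dots\to Y_1\to Y_0=Y\]
such that $\Types(Y_k)\subset\Types(Y)\setminus\{(I,J)\}$.
\end{thm}

\parit{Proof of Theorem \ref{thm:main}.}
By Proposition~\ref{prop:special} we can apply Proposition~\ref{prop:step} repeatedly. After finitely many steps the set of types is empty, and the grid criterion applies.
\qeds

The rest of the section is devoted to Proposition~\ref{prop:step}. Fix colors $i\in I$ and $j\in J$; all the ramifications will use this pair of colors. The cubes of $Y$ have side $1$, so those of $Y_c$ will have side $2^{-c}$.

\parbf{The constants.}
Choose $R_0$ such that every type of an $R_0$-grid in $Y$ belongs to $\Types(Y)$. For each vertex $x$ of $Y$, let $B_x$ be the smallest convex subcomplex that contains all cubes having a vertex at combinatorial distance at most $R_0$ from $x$. By cocompactness the diameters of all $B_x$ are bounded by some number $d$.

By the separation lemma, $Y$ has a labelling $\ell$ such that distinct hyperplanes with equal labels are at distance more than $d$. Let $S$ be its set of labels. List all pairs consisting of a label of color $i$ and a label of color $j$:
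\[(\alpha_1,\beta_1),\dots,(\alpha_k,\beta_k).\]
This defines $k$.

Denote by $Y_c^*$ the subdivision of $Y_c$ into cubes of side $2^{-k}$, and set $Y^*=Y_0^*$. Then $Y_k^*=Y_k$, and the maps $Y_c^*\to Y_{c-1}^*$ are cubical. In $Y_c^*$ each hyperplane $U$ of $Y_c$ is replaced by $2^{k-c}$ parallel \emph{copies} of the same color. An edge path in $Y_c^*$ \emph{traverses} $U$ if it crosses all these copies.

Select one copy of each hyperplane of $Y$. A vertex $y$ of $Y^*$ lies on the same sides of the selected copies as a unique vertex of $Y$, which is a corner of the smallest cube containing $y$. We call it the \emph{rounding} of $y$. Rounding turns a quadrant in $Y^*$ into a quadrant in $Y$ of the same type, once repeated rows and columns are deleted. So $\Types(Y^*)\subset\Types(Y)$.

It follows that there is a number $N$ with the following property.
\begin{itemize}
\item[$({*})$] In any quadrant of type $(I,J)$ in $Y^*$, every $N$ consecutive edges of the horizontal side include one of color $i$, and every $N$ consecutive edges of the vertical side include one of color $j$.
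\end{itemize}
Indeed, otherwise $Y^*$ would contain arbitrarily large grids of type $(I\setminus\{i\},J)$ or $(I,J\setminus\{j\})$, contrary to minimality. Set
\[\varepsilon=\frac1{3\cdot2^k\cdot N\cdot|S|}.\]

\parbf{The random choice.}
Assume that $Y_{c-1}$ has been constructed, where $1\le c\le k$. Call an $R$-grid in $Y_{c-1}^*$ \emph{dangerous} if its projection to $Y^*$ is a grid whose horizontal side traverses at least $\varepsilon\cdot R$ hyperplanes of $Y$ labelled $\alpha_c$, and whose vertical side traverses at least $\varepsilon\cdot R$ hyperplanes labelled $\beta_c$.

For a hyperplane $U$ of $Y_{c-1}$, denote by $\bar U$ the hyperplane of $Y$ over which it lies.

\begin{thm}{Selection lemma}\label{lem:select}
There are an integer $R_c\ge1/\varepsilon$ and a simple ramification $Y_c\to Y_{c-1}$ with the following properties.
\begin{itemize}
\item[(a)] If $U\cap V$ is a chosen locus, then $\ell(\bar U)=\alpha_c$ and $\ell(\bar V)=\beta_c$.
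\item[(b)] Distinct chosen loci with the same pair $(\bar U,\bar V)$ are at distance more than $3^{c-1}\cdot d$.
\item[(c)] For every dangerous $R_c$-grid there is a chosen locus $U\cap V$ such that the horizontal side traverses $U$ and the vertical side traverses $V$.
\end{itemize}
\end{thm}

\parit{Proof.}
By Proposition~\ref{prop:special} and the separation lemma, $Y_{c-1}$ has a labelling $\mu$ such that distinct hyperplanes with equal labels are at distance more than $3^{c-1}\cdot d$. Let $m$ be the number of its labels. The labelling $\mu$ is now fixed; neither $m$ nor the constants $C_1$ and $C_2$ below depend on $R$.

For a large integer $R$, let $\ell_R$ be the refinement of $\ell$ given by the separation lemma. Label $Y_{c-1}$ by
\[U\mapsto(\ell_R(\bar U),\ \mu(U)).\]
The projection $Y_{c-1}\to Y$ is equivariant, so this labelling is invariant under a subgroup $\Gamma_R$ of index at most $e^{C_1\cdot R}$ in the deck group of $Y_{c-1}$.

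For every pair $(a,b)$ of $\ell_R$-labels that refine $\alpha_c$ and $\beta_c$, pick a pair $\xi(a,b)$ of $\mu$-labels, uniformly and independently at random. Let $P$ consist of the pairs of labels $((a,u),(b,v))$ with $\xi(a,b)=(u,v)$. Property (a) holds for any outcome. So does (b), because chosen loci with the same $(\bar U,\bar V)$ have the same $\mu$-labels.

Fix a dangerous $R$-grid. Consider a hyperplane of $Y$ traversed by the projection of one of its sides. The side itself then traverses a hyperplane of $Y_{c-1}$ lying over it. Indeed, at the first of the $2^k$ crossings the side enters the open carrier of such a hyperplane. While it is there, its edges of that color cross the copies of this hyperplane, all in the same direction.

So we get hyperplanes $U_1,\dots,U_r$ and $V_1,\dots,V_r$ of $Y_{c-1}$, with $r\ge\varepsilon\cdot R$, traversed by the horizontal and vertical sides respectively. The hyperplanes $\bar U_1,\dots,\bar U_r$ are distinct, are labelled $\alpha_c$, and are at distance at most $R$ from each other. Hence their $\ell_R$-labels are distinct. The same holds for $\bar V_1,\dots,\bar V_r$, with $\beta_c$ in place of $\alpha_c$. Therefore the $r^2$ events
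\[\xi(\ell_R(\bar U_p),\ell_R(\bar V_q))=(\mu(U_p),\mu(V_q))\]
are independent, and each has probability $m^{-2}$. Any one of them gives the locus required in (c) for this grid, and for all its $\Gamma_R$-translates.

A grid is determined by two edge paths of length $R$ from a common vertex. So there are at most $e^{C_2\cdot R}$ orbits of $R$-grids under $\Gamma_R$. The probability that (c) fails is thus at most
\[e^{C_2\cdot R}\cdot(1-m^{-2})^{\varepsilon^2\cdot R^2},\]
which is less than $1$ for large $R$.
\qeds

Applying the lemma for $c=1,\dots,k$, we get the sequence $Y_k\to\dots\to Y_0$.

\begin{thm}{Lemma}\label{lem:bounded}
Let $B\subset Y$ be a convex subcomplex of diameter at most $d$. Then each component of its preimage in $Y_c$ has diameter at most $3^c\cdot d$.
\end{thm}

\parit{Proof.}
The preimage of a full subcomplex under a simplicial map is full. So all these components are convex subcomplexes.

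We use induction on $c$. Let $B''$ be a component in $Y_c$, and let $B'$ be the component in $Y_{c-1}$ below it. If a chosen locus $U\cap V$ meets $B'$, then $\bar U$ and $\bar V$ meet $B$. By \ref{lem:select}(a) and the choice of $\ell$, there is at most one such pair $(\bar U,\bar V)$. By \ref{lem:select}(b) and the induction hypothesis, $B'$ meets at most one chosen locus.

If it meets none, then $B''$ is an isometric copy of $B'$. Otherwise let $Z$ be the intersection of $B'$ with this locus; it is compact and convex. The geodesic from a point of $B'$ to the nearest point of $Z$ meets $Z$ only at its end. Lifting these geodesics, we get a retraction of $B''$ onto the preimage $Z''$ of $Z$ in $B''$. It moves points by at most $\operatorname{diam}B'$.

In particular $Z''$ is connected. The map $Z''\to Z$ is an unramified cover, so $Z''$ is an isometric copy of $Z$. It follows that $\operatorname{diam}B''\le3\cdot\operatorname{diam}B'$.
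\qeds

\parit{Proof of Proposition \ref{prop:step}; no new types appear.}
Take a quadrant of type $(I',J')$ in $Y_k$. Project its sides to $Y^*$ and round them. We get two edge paths in $Y$, possibly with pauses, that start at a common vertex $x$. Their colors belong to $I'$ and $J'$ respectively. Every hyperplane crossed by the first path crosses every hyperplane crossed by the second, since their selected copies meet in the image of a square of the quadrant.

Each side of the quadrant is unbounded. By Lemma~\ref{lem:bounded}, its projection leaves $B_x$. So the two rounded paths reach vertices $x'$ and $x''$ at combinatorial distance more than $R_0$ from $x$.

A combinatorial geodesic from $x$ to $x'$ crosses only hyperplanes crossed by the first path, and similarly for $x''$. Hence initial segments of two such geodesics are the sides of an $R_0$-grid of type $(I',J')$. By the choice of $R_0$, we get $(I',J')\in\Types(Y)$.

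\parit{The type $(I,J)$ disappears.}
Suppose that $\Phi$ is a quadrant of type $(I,J)$ in $Y_k$. By the first part and the minimality of $(I,J)$, color $i$ occurs on its horizontal side and color $j$ on its vertical side.

Let us show that $\Phi$ projects to a quadrant in $Y^*$. Take a row of squares of $\Phi$ whose vertical edges have color $j$. Its midline is a geodesic edge path in a hyperplane $V$ of $Y_k$ of color $j$.

For $c<k$, the image of $V$ in $Y_c$ lies in a copy of a hyperplane of color $j$. Since $2^{k-c}$ is even, this copy is disjoint from all hyperplanes of $Y_c$ of color $j$, and hence from the chosen loci. So $Y_k\to Y^*$ is unramified along $V$, and it maps $V$ onto a hyperplane of $Y^*$ as a covering. Hyperplanes are simply connected, so this map is an isomorphism.

Therefore the projection of the midline crosses no hyperplane twice. The same is then true for the projection of the horizontal side, which crosses the same hyperplanes. The argument applies to the vertical side too. Thus $\Phi$ projects to a quadrant $\bar\Phi$ in $Y^*$, and consequently to a quadrant in each $Y_c^*$.

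Apart from fewer than $2^k$ initial ones, the edges of color $i$ on the horizontal side of $\bar\Phi$ come in consecutive groups of $2^k$, and each group traverses one hyperplane of $Y$. By $({*})$, the first edges of these groups have lower density at least $1/(2^k\cdot N)$ along the side. So for some label $\alpha$, the first edges of the groups labelled $\alpha$ have upper density at least $3\cdot\varepsilon$.

Hence, for any integer $R\ge1/\varepsilon$, some segment of $R$ edges contains at least $2\cdot\varepsilon\cdot R$ such first edges. All but at most one of the corresponding groups are completed within the segment. So it traverses at least $\varepsilon\cdot R$ hyperplanes labelled $\alpha$. In the same way we get a label $\beta$ for the vertical side.

Take $c$ such that $(\alpha,\beta)=(\alpha_c,\beta_c)$. We have shown that the image of $\Phi$ in $Y_{c-1}^*$ contains a dangerous $R_c$-grid. Let $U\cap V$ be the chosen locus provided by \ref{lem:select}(c).

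Consider the rectangle in $\Phi$ bounded by the midlines of four strips of squares: those dual to the first and last copies of $U$, and to the first and last copies of $V$. Its boundary projects to a loop in $(0,1)^2\times(U\cap V)$ that winds once around $U\cap V$. The image of the same boundary in $Y_c$ is a closed lift of this loop. This contradicts Observation~\ref{obs}.
\qeds

\section{Case of the torus}

\parit{Proof of Theorem \ref{thm:torus}.}
Apply Theorem~\ref{thm:main} to $\TT^n$, using the coordinate directions as colors, and denote the result by $M$. Then (b) holds.

Let $\mathcal C$ be the flat cone of angle $4\cdot\pi$; we identify it with $\mathbb C$, equipped with the metric pulled back by $z\mapsto z^2$. We claim that each point of $M$ has a neighborhood isometric to a neighborhood of the origin in
\[\mathcal C^r\times\RR^{n-2\cdot r}.\]
Moreover, after a translation and a permutation of the real coordinates of $\TT^n$, the projection takes the form
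\begin{equation}\label{eq:model}
(z_1,\dots,z_r,y_1,\dots,y_{n-2\cdot r})\mapsto(z_1^2,\dots,z_r^2,y_1,\dots,y_{n-2\cdot r}).
\end{equation}

This follows by induction on the number of simple ramifications. Suppose the current cubes have side $h$. At a point of an earlier locus, the two coordinates normal to that locus belong to $h\cdot\ZZ$. At a point of a newly chosen locus, the coordinates $x_i$ and $x_j$ belong to $\tfrac h2+h\cdot\ZZ$. So at such a point $x_i$ and $x_j$ are among the $y$-coordinates, and the ramification replaces their plane by a new factor $\mathcal C$. The claim follows.

The transition maps between the charts \eqref{eq:model} are composed of translations, permutations, sign changes, squares, and square roots away from zero. So these charts make $M$ a closed smooth manifold.

In polar coordinates the metric of $\mathcal C$ is $d\rho^2+(2\cdot\rho)^2\cdot d\theta^2$. Take $\delta>0$ much smaller than the side of the cubes of $M$. Let $\varphi$ be a smooth convex function on $[-\delta,\infty)$ that equals $\rho+\delta$ near $-\delta$ and equals $2\cdot\rho$ for $\rho\ge2\cdot\delta$. Then $d\rho^2+\varphi(\rho)^2\cdot d\theta^2$ is a smooth metric of non-positive curvature on the plane. By a radial diffeomorphism we regard it as a smooth rotationally symmetric metric on $\mathbb C$ that agrees with the cone metric for $\rho\ge3\cdot\delta$.

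The open star of each vertex of $M$ is a chart as in \eqref{eq:model}. Shrink these stars by the factor $\tfrac23$; they still cover $M$. In each of them replace the metric of every factor $\mathcal C$ by the smoothed one. The loci are subcomplexes, so a locus that comes within $3\cdot\delta$ of a shrunken star passes through its vertex. Therefore the new metrics agree on overlaps. The result is locally a product of non-positively curved surfaces and a Euclidean space, which proves (a).

Finally, let $f\colon M\to\RR/\ZZ$ be the pullback of $x_1+\dots+x_n$. In a chart \eqref{eq:model} it is a constant plus
\[\sum_{p}(\operatorname{Re}z_p^2+\operatorname{Im}z_p^2)+\sum_q y_q.\]
If $n$ is odd, then $n-2\cdot r\ge1$, so $f$ has no critical points. By Ehresmann's theorem it is a smooth fiber bundle, which proves (c).
\qeds

\parit{Proof of Corollary \ref{cor:fiber}.}
Let $n\ge5$ be odd, and let $F$ be a component of a fiber of $f$. Then $F\times\RR$ covers $M$, so $F$ is a closed aspherical manifold, and $\pi_1M=\pi_1F\rtimes\ZZ$. The monodromy has infinite order in $\operatorname{Out}(\pi_1F)$, since otherwise $\pi_1M$ would contain $\ZZ^2$.

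By the theorems of Paulin \cite{paulin} and Bestvina--Feighn \cite{BF}, a torsion-free hyperbolic group with infinite outer automorphism group splits over a trivial or cyclic subgroup. Suppose $\pi_1F$ has such a splitting. The vertex groups have infinite index, so they are fundamental groups of non-compact aspherical $(n-1)$-manifolds. The edge group has no homology in degree $n-2$. The Mayer--Vietoris sequence then gives $H_{n-1}(F;\ZZ_2)=0$, a contradiction. So $\pi_1F$ is not hyperbolic.
\qeds

\section{Case of Salvetti complexes}

A Salvetti complex has a map to $\RR/\ZZ$ that is the sum of the coordinates on each cube. We pull it back to all ramifications and call it the \emph{height}. The \emph{ascending link} of a cube is the full subcomplex of its link spanned by the edge directions in which the height increases. The \emph{descending link} is defined in the same way.

For tori we used that the dimension is odd. The next lemma provides a substitute for this assumption.

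\begin{thm}{Lemma}\label{lem:odd}
Every non-empty finite simplicial complex $K$ is homotopy equivalent to a finite flag complex $L$ in which each non-empty simplex with an even number of vertices has contractible link.
\end{thm}

\parit{Proof.}
After a barycentric subdivision, $K$ is flag. Let the vertices of $L$ be the non-empty simplices of $K$; a collection of them spans a simplex if their union is a simplex of $K$. Then $L$ is flag. The maximal simplices of $K$ and of $L$ form covers with the same nerve, so $L$ is homotopy equivalent to $K$.

Let $\Delta$ be a simplex of $L$ with an even number of vertices, and let $\sigma$ be their union. The number of non-empty faces of $\sigma$ is odd, so one of them is not a vertex of $\Delta$. The link of $\Delta$ is a cone with this face as its tip.
\qeds

\parit{Proof of Theorem \ref{thm:BB}.}
Apply Theorem~\ref{thm:main} to the Salvetti complex of $L$. At each stage, call a vertex \emph{old} if it projects to the vertex of the Salvetti complex. The chosen loci miss all vertices, so the links of old vertices never change. Their ascending and descending links are copies of $L$. Identifying the two directions of each generator retracts the whole link onto either of them.

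We claim that at each stage every cube of even dimension, other than an old vertex, has contractible ascending and descending links. For the Salvetti complex this is Lemma~\ref{lem:odd}.

Consider an even-dimensional cube $[\sigma,\tau]$ in a simple ramification. By \eqref{eq:link}, its ascending link is the join of the ascending part of $\Sigma_\sigma$ and the ascending link of the cube below $\tau$. If $\sigma$ has a segment as a factor, then the first of these is a cone. Otherwise $\sigma$ is a vertex or an octagon, so $\dim\tau$ is even. Then the second is contractible by induction, unless $\sigma=\tau$ is an old vertex. The same argument works for descending links, and the claim follows.

Let $G$ be the fundamental group of the final complex, and let $Y$ be its universal cover. The group $G$ is torsion-free and hyperbolic. The height lifts to a function $f\colon Y\to\RR$, which is a Morse function in the sense of \cite{BB}. Each ascending or descending link of a vertex is contractible or homotopy equivalent to $K$. In particular these links are non-empty, so $f$ is unbounded. Thus $G$ acts on its values through an infinite cyclic group; let $H$ be the kernel.

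By \cite[Theorem 4.1]{BB}, the group $H$ is of type $\FP_m(A)$ if all these links have vanishing reduced $A$-homology in degrees less than $m$. It is finitely presented if they are simply connected, and of type $\FP$ if they are acyclic. This gives (c) and the ``if'' parts of (a) and (b).

For the converse, set $Z_t=f^{-1}[-t,t]$; the group $H$ acts on it freely and cocompactly. By the Morse lemma \cite[\S2]{BB}, for $t\ge1$ the space $Z_t$ is obtained from $Z_1$, up to homotopy, by coning off ascending and descending links. Let $p$ be the least degree with $\tilde H_p(K;A)\ne0$. Then the map
\[\tilde H_p(Z_1;A)\to\tilde H_p(Z_t;A)\]
is onto for all $t\ge1$.

There are old vertices $v$ of arbitrarily large height. For $t$ slightly less than $f(v)$, the set $Z_t$ contains a copy of the descending link of $v$ and misses $v$. Compose the geodesic projection $Y\setminus\{v\}\to\Link v$ with the retraction onto the descending link. This shows that $L$ is a homotopy retract of $Z_t$, so $\tilde H_p(Z_t;A)\ne0$.

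Hence the displayed map is non-zero for all $t$. By Brown's criterion \cite{brown}, it would vanish for large $t$ if $H$ were of type $\FP_{p+1}(A)$. This proves (a).

If $K$ is disconnected, then by (a) the group $H$ is not finitely generated. If $K$ is connected but not simply connected, the same argument shows that all $Z_t$ are connected and that $\pi_1Z_1\to\pi_1Z_t$ is onto and non-trivial for all $t$. By Brown's criterion for finite presentability \cite{brown}, $H$ is not finitely presented. This proves (b).
\qeds

\end{document}
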